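\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\oG}{\overline{G}}
\newcommand{\Zl}{\overline{\ZZ}_\ell}
\newcommand{\el}{\mathrm{ell}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
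\let\wt=\widetilde
\let\wh=\widehat

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem 1}
\newtheorem*{thmB}{Theorem 2}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Modular unipotent representations of $p$-adic groups]
{Modular classification of unipotent\\ representations of $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the simple unipotent modules in characteristic $\ell$ of a split
reductive $p$-adic group are in bijection with the enhanced Deligne--Langlands
parameters modulo $\ell$, provided that $\ell$ divides neither $p$ nor the order
of the Weyl group. The bijection comes from a basic set over $\QQ$, which we
construct for all modules of depth zero. The main step holds for every reductive
$p$-adic group and every $\ell\ne p$: each simple module is a rational
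combination of $\ell$-reductions, and modulo parabolic induction it is
determined by its Brauer character on elliptic elements. We obtain this by
showing that the cocentre of the $\ell$-adic Hecke algebra has no torsion.
\end{abstract}

\maketitle

\section{Introduction}

Let $\bG$ be a connected reductive group over a finite extension $F$ of $\QQ_p$
with residue field $\FF_q$. Let $W$ be its absolute Weyl group, $G=\bG(F)$, and
$k=\overline{\FF}_\ell$ for a prime $\ell\neq p$. A simple smooth $kG$-module is
\emph{unipotent} if its invariants under the pro-unipotent radical of some
parahoric subgroup meet a unipotent $\ell$-block of the reductive quotient. Our
aim is to parametrise these modules.

For $\bG$ split with dual group $G^\vee$, a \emph{parameter modulo $\ell$} is a
pair $(s,N)$, with $s\in G^\vee(k)$ semisimple and $N$ a nilpotent element of the
Lie algebra such that $\Ad(s)N=qN$. It lifts canonically to a tempered unramified
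Langlands parameter (see \S\ref{sec:param}). We let $A(s,N)$ be the component
group of the centraliser of this lift, taken modulo the centre of $G^\vee$. To
each $\rho\in\Irr A(s,N)$ the correspondence of Lusztig and Solleveld
\cite{Lu95,So} attaches a tempered unipotent representation $\pi(s,N,\rho)$. We
write $\pi(s,N,\rho)^*$ for its Aubert dual.

\begin{thmA}
 Assume that $\bG$ is split and that $\ell\nmid p|W|$. Let $(s,N)$ run over the
 conjugacy classes of parameters modulo $\ell$ and $\rho$ over $\Irr A(s,N)$.
 Then the $\ell$-reductions of the $\pi(s,N,\rho)^*$ form a basis of the rational
 Grothendieck group of unipotent $kG$-modules. Moreover, there is a bijection
 $(s,N,\rho)\mapsto S(s,N,\rho)$ onto the simple unipotent $kG$-modules such
 that $S(s,N,\rho)$ occurs in the $\ell$-reduction of $\pi(s,N,\rho)^*$.
\end{thmA}

There is no condition on the order of $q$ modulo $\ell$, so the theorem covers
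the non-banal case. For finite reductive groups, Geck and Hiss \cite{GH91,Ge93}
proved that the unipotent characters form a basic set. Dudas and Malle
\cite{DM18} showed that the cuspidal ones stay irreducible, and pointed to
applications to $p$-adic groups. Brunat, Dudas and Taylor \cite{BDT} then
obtained unitriangularity. For $p$-adic groups, Vign\'eras \cite{Vi98,Vi01}
classified the simple modules of $\GL_n(F)$, and M\'\i nguez and S\'echerre
\cite{MS14} those of its inner forms. For general $\bG$, Zhu's categorical
correspondence \cite{Zhu} has a unipotent version modulo $\ell$, which is an
embedding of derived categories. To our knowledge, the simple modules had not
been enumerated by parameters beyond type $A$ and groups of small rank, unless
$\ell$ is banal.

\smallskip

We deduce Theorem~1 from a basic set for all modules of depth zero, valid also
for unitary groups and for inner forms (Theorem~\ref{thm:basic}). The obstacle
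to transporting the results for finite groups is that a simple module is not
determined by its restrictions to compact subgroups. We overcome it by the
following theorem, which has no hypothesis on the group, the depth or
$\ell\neq p$.

\begin{thmB}
 Let $\bG$ be any connected reductive group over $F$ and let $\ell\ne p$.
 \begin{enumerate}[label=\rm(\alph*)]
  \item The class of every simple $kG$-module is a rational linear combination
   of $\ell$-reductions of integral $\overline{\QQ}_\ell$-representations.
  \item A virtual $kG$-module is a rational linear combination of properly
   induced modules if and only if its Brauer character vanishes on the
   $\ell$-regular elliptic elements.
 \end{enumerate}
\end{thmB}

In (b) the centre should be compact; in general one first divides by a central
lattice. Part (a) is a form of Brauer's theorem on the surjectivity of the
decomposition map, known for the inner forms of $\GL_n$ \cite{MS14}. Part (b) is
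a modular version of a theorem of Kazhdan \cite{Ka86}. The closest earlier work
is that of Dat \cite{Da12}, who introduced Brauer characters in this setting, and
that of He and Ciubotaru--He \cite{He18,CH21} on the cocentre and the trace
Paley--Wiener theorem with modular coefficients.

\smallskip

Our proof of Theorem~2 adapts two devices from finite groups: the classes of
idempotents in the cocentre, and Brauer's $\ell$-th power map. The finiteness
theorem of Dat, Helm, Kurinczuk and Moss \cite{DHKM} provides the idempotents,
after completion at a point of the centre. We show that the $\ell$-adic cocentre
is torsion-free, so that identities between their classes can be tested in
characteristic zero.

Theorem~1 falls short of the known results for $\GL_n$ in two respects. The basis
is obtained over $\QQ$ and not over $\ZZ$. And we do not prove that the
decomposition matrix is unitriangular, which would make the bijection unique.

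\smallskip

Section~\ref{sec:lift} contains the proof of Theorem~2. In
Section~\ref{sec:basic} we extend the theorem of Geck and Hiss to stabilisers of
facets, construct the basic set and derive Theorem~1.

\section{Lifting simple modules}\label{sec:lift}

In this section $\bG$ and $\ell\neq p$ are arbitrary. We put
$K=\overline{\QQ}_\ell$ and fix an isomorphism $K\cong\CC$, hence a square root
of $q$. All representations are smooth. Levi subgroups are Levi complements of
parabolic $F$-subgroups.

\subsection{Grothendieck groups}\label{sec:groth}
Let $R(G)$ and $R_k(G)$ be the Grothendieck groups of representations of finite
length over $K$ and $k$. An integral representation $\pi$ has a well-defined
reduction $d\pi\in R_k(G)$, and $d$ commutes with normalised parabolic induction
$i_M^G$. Over $k$, the functor $i_M^G$ and the Jacquet functor $r_M^G$ preserve
finite length and satisfy the geometric lemma (see \cite[Ch.~II]{Vi96} for all
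this). We denote by $R^\el(G)$ and $R_k^\el(G)$ the quotients of $K\otimes R(G)$
and $K\otimes R_k(G)$ by the span of the properly induced representations.

Fix a uniformiser of $F$. The values at it of the cocharacters of the maximal
split central torus form a lattice $\Lambda_G\subset G$. We set
$\oG=G/\Lambda_G$. Every character of $\Lambda_G$ extends to an unramified
character of $G$, and $k$-valued characters have Teichm\"uller lifts. Twisting
therefore reduces our questions to $\oG$.

An element of $\oG$ is \emph{compact} if it lies in a compact subgroup. It is
\emph{$\ell$-regular} if it lies in a compact subgroup of pro-order prime
to~$\ell$. Both conditions define open, closed, conjugation-stable subsets.
Elliptic elements are understood to be regular semisimple. They are compact.

Let $\cO$ be the ring of integers of a finite extension $E\subset K$ of
$\QQ_\ell$, with uniformiser $\varpi$. We shall enlarge $E$ whenever convenient.
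Let $\cH=C_c^\infty(\oG,\cO)$ be the Hecke algebra, for a Haar measure giving
$p$-power volume to open pro-$p$ subgroups. Its \emph{cocentre}
$C=\cH/[\cH,\cH]$ is also the module of coinvariants for conjugation
\cite[\S1]{He18}. In particular the characteristic function of an open, closed,
conjugation-stable subset acts on $C$ by multiplication.

The algebra $\cH$ is the direct sum of its components $\cH_r$ of given depth~$r$,
and $\cH_r$ is Morita equivalent to $A=e_J\cH_re_J$, where $e_J$ is the
idempotent of a small enough open pro-$p$ subgroup $J$ \cite[Appendix]{Da09}.
Thus $C_r=A/[A,A]$ is a direct summand of $C$. By \cite[Thm.~1.1]{DHKM}, $A$ is a
finite module over its centre $Z$, which is a finitely generated $\cO$-algebra.

The character by which $Z$ acts on an irreducible representation of depth $r$
will be called its \emph{infinitesimal character}. Over $K$, the representation
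is integral if and only if this character takes values in $\Zl$, and if and only
if its supercuspidal support is integral \cite[\S1]{DHKM}. Two simple
$k\oG$-modules are \emph{linked} if they have the same depth and infinitesimal
character. Linkage classes are finite. If $\sigma$ is irreducible over $K$, then
$Z$ acts on $i_M^G\sigma$ through a single character.

\subsection{Results in characteristic zero}\label{sec:char0}
We shall use the following theorems. Their versions for $\oG$ follow from those
for $G$ by unramified twisting. We write $\Theta_\pi$ for the character of $\pi$.

\begin{enumerate}[label=(H\arabic*)]
 \item An element of $K\otimes C$ is zero if it has trace zero on all irreducible
  representations, or if all its regular semisimple orbital integrals vanish
  \cite[Thm.~0]{Ka86}.
 \item An element of $K\otimes C$ has trace zero on all properly induced
  representations if and only if its regular semisimple orbital integrals vanish
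  off the elliptic set \cite[Thm.~A]{Ka86}. Let $C^\el$ be the space of these
  elements.
 \item For each $r$ there are finitely many pairs $(M_i,\sigma_i)$, with
  $\sigma_i$ irreducible, such that the $i_{M_i}^G(\sigma_i\otimes\chi)$, for
  $\chi$ unramified and trivial on $\Lambda_G$, span the depth $r$ part of
  $K\otimes R(\oG)$. Every linear form on the depth $r$ part of $R^\el(\oG)$ is
  the trace of an element of $K\otimes C_r$ \cite{BDK}.
 \item A virtual representation is zero in $R^\el(\oG)$ if and only if its
  character vanishes on the elliptic set. For each $\pi$ there is
  $f_\pi\in C^\el$ whose orbital integral at an elliptic $g$ is
  $\Theta_\pi(g^{-1})$. The $f_\pi$ span $C^\el$, and $f_\pi$ has trace zero
  outside the Bernstein components meeting $\pi$ (see \cite{Ka86} and
  \cite[\S III.4]{SS}).
\end{enumerate}

\subsection{The cocentre}

\begin{prop}\label{prop:tf}
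 The $\cO$-module $C$ is torsion-free.
\end{prop}

\begin{proof}
Let $G^1$ be the common kernel of the unramified characters. As a space with the
conjugation action, $\oG$ is a finite disjoint union of cosets of $G^1$ in $G$.
So we may argue with $G$. Let $f\in C_c^\infty(G,\cO)$ have torsion class. All
centralisers in $G$ are unimodular, and the orbital integral over any conjugacy
class converges \cite{Rao}. These integrals are invariant distributions, so they
all vanish on $f$.

Let $X$ be a fibre of the map $c\colon G\to(\bG/\!/\bG)(F)$. It is a finite union
of conjugacy classes. We choose invariant open subsets
$\emptyset=X_0\subset\cdots\subset X_n=X$ such that each
$O_i=X_i\setminus X_{i-1}$ is one class. Integration along a centraliser maps
$C_c^\infty(G,\cO)$ onto $C_c^\infty(O_i,\cO)$, since $p$ is invertible in $\cO$.
The coinvariants of the former under translation are $\cO$. Hence those of
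$C_c^\infty(O_i,\cO)$ are cyclic, and the invariant measure identifies them with
$\cO$.

We claim that a function $f'\in C_c^\infty(X_i,\cO)$ whose orbital integrals all
vanish is zero in the coinvariants. Indeed, its restriction to $O_i$ is zero in
the coinvariants by the above. So $f'$ is equivalent to a function supported in
$X_{i-1}$, whose orbital integrals again vanish. The claim follows by induction.

Thus $f|_X$ is a finite sum of functions $h-h^g$. Extend each $h$ to $G$. The
difference between $f$ and the extended sum has compact support disjoint from
$X$. Therefore $1_{c^{-1}(V)}f$ has class zero for every small enough compact
open neighbourhood $V$ of $c(X)$. We conclude by partitioning the image under $c$
of the support of $f$ into finitely many compact open sets with this property.
\end{proof}

\begin{cor}\label{cor:int}
 An irreducible representation of $\oG$ with non-zero image in $R^\el(\oG)$ is
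 integral. This applies in particular to discrete series.
\end{cor}

\begin{proof}
Let $y$ be its infinitesimal character. The space $R^\el(\oG)$ is graded by
infinitesimal characters. By (H3) and (H1), after enlarging $E$ there is
$0\ne f\in C_r$ with $zf=y(z)f$ for all $z\in Z$. Some regular semisimple orbital
integral is non-zero on $f$. Suitably normalised, it takes values in $\cO$ on
$C$. So $y(Z)$ is a bounded subring of $K$, and lies in $\Zl$.
\end{proof}

\subsection{Virtual lifts}\label{sec:virt}
The following is Theorem~2(a).

\begin{thm}\label{thm:lift}
 The reductions of the integral irreducible representations of $\oG$ span
 $\QQ\otimes R_k(\oG)$.
\end{thm}

Fix a linkage class $\cB$ of depth $r$. We take $E$ so large that the members of
$\cB$ are defined over $\cO/\varpi$. Then $\cB$ is the set of simple modules
killed by a maximal ideal $\fm$ of $Z$. Let $\wh Z$ be the completion at $\fm$,
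and put $\wh A=A\otimes_Z\wh Z$ and
$\wh C=C_r\otimes_Z\wh Z=\wh A/[\wh A,\wh A]$. We say that an irreducible $\pi$
\emph{lies over} $\cB$ if it is integral and $d\pi$ is supported on $\cB$. In that
case $\wh A$ acts on $\pi^J$.

\begin{prop}\label{prop:dense}
 The $\cO$-module $\wh C$ is torsion-free. An element of $E\otimes\wh C$ with
 trace zero on all irreducible representations lying over $\cB$ is zero.
\end{prop}

\begin{proof}
The first assertion follows from Proposition~\ref{prop:tf}, as $\wh Z$ is flat
over $Z$. For the second, we may assume that the $\sigma_i$ in (H3) are defined
over $E$. Let $B$ be the product over $i$ of the coordinate rings of the groups
of characters $\chi$ appearing there. It is a reduced finite algebra over
$Z[1/\varpi]$, by Bernstein's description of the centre. Taking traces on the
families $i_{M_i}^G(\sigma_i\otimes\chi)$ gives a $Z$-linear map
$E\otimes C_r\to B$, which is injective by (H1). By flatness $E\otimes\wh C$
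embeds in $B\otimes_Z\wh Z$.

This last ring is reduced, because $Z$ is excellent. It is finite over
$\wh Z[1/\varpi]$, so it is a Jacobson ring whose residue fields are finite over
$E$. Its closed points correspond to those $i_{M_i}^G(\sigma_i\otimes\chi)$ whose
constituents lie over $\cB$. Our element vanishes at all of them, so it is zero.
\end{proof}

The ring $\wh A$ is semiperfect. For $S\in\cB$ let $e_S\in\wh A$ be a primitive
idempotent which does not kill $S^J$. To a homomorphism
$\phi\colon R_k(\oG)\to\ZZ$ vanishing on the simple modules outside $\cB$ we
attach the element $\epsilon_\phi=\sum_{S\in\cB}\phi(S)e_S$ of $\wh C$. For $\pi$
lying over $\cB$ and $S\in\cB$ we have
\begin{equation}\label{eq:eps}
 \tr(\epsilon_\phi,\pi)=\phi(d\pi),\qquad
 \tr(\epsilon_\phi,S)=\phi(S)\bmod\ell .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Suppose that the reductions do not span $\QQ\cB$. Then some $\phi$ as above, not
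divisible by $\ell$, vanishes on all of them. By \eqref{eq:eps} and
Proposition~\ref{prop:dense} we get $\epsilon_\phi=0$ in $\wh C$. The second
formula in \eqref{eq:eps} now shows that $\ell$ divides $\phi$, a contradiction.
\end{proof}

\subsection{Brauer characters}
Given $x\in K\otimes R_k(\oG)$, choose a combination $\wt x$ of integral
representations with $d\wt x=x$. The \emph{Brauer character} $\theta_x$ is the
restriction of $\Theta_{\wt x}$ to the $\ell$-regular, regular semisimple
elements. It does not depend on $\wt x$. Indeed, $\Theta_{\wt x}(g)$ is the trace
of $g$ on $\wt x^{J'}$ for all small open pro-$p$ subgroups $J'$ normalised by
$g$, and this trace is the value at $g$ of the usual Brauer character of
$x^{J'}$.

The next result contains Theorem~2(b).

\begin{thm}\label{thm:ell}
 An element $x\in K\otimes R_k(\oG)$ is zero in $R_k^\el(\oG)$ if and only if
 $\theta_x$ vanishes on the $\ell$-regular elliptic elements.
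\end{thm}

\begin{proof}
Let $I$ be the saturation in $R_k(\oG)$ of the subgroup generated by properly
induced modules. We apply Theorem~\ref{thm:lift} to the Levi subgroups. It shows
that $\QQ\otimes I$ is spanned by reductions of properly induced representations,
which gives the ``only if'' part. It also shows that each simple $kM$-module
$\sigma$ occurs in the reduction of an irreducible representation. So the
constituents of $i_M^G\sigma$ are linked, and $I$ is graded by linkage classes.
In particular $R_k(\oG)/I$ is free.

Now suppose that $\theta_x$ vanishes on the $\ell$-regular elliptic elements and
that $x\notin K\otimes I$. Modify $x$ by an element of $K\otimes I$ and rescale
it. We may then assume that $x\in\Zl\otimes R_k(\oG)$ and that $\phi(x)$ is a
unit, for some $\phi\colon R_k(\oG)\to\ZZ$ which vanishes on $I$ and outside one
linkage class $\cB$. We keep the notation of \S\ref{sec:virt}.

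\smallskip
We first show that $\epsilon_\phi$ comes from an element of $C_r$. Consider the
linear form on $R(\oG)$ which sends an irreducible $\pi$ to $\phi(d\pi)$ if $\pi$
is integral, and to zero otherwise. It kills the properly induced
representations. By (H3) it is the trace of some $f\in E\otimes C_r$, after
enlarging $E$, and it is supported on a finite set $Y$ of infinitesimal
characters. These all reduce to $\fm$.

By (H1), $f$ is killed by the ideal of $Y$ in $Z$. Hence its class in
$(E\otimes C_r)/C_r$ is killed by a power of $\fm$. By \eqref{eq:eps} and
Proposition~\ref{prop:dense}, the image of $f$ in $E\otimes\wh C$ is
$\epsilon_\phi$. So this class dies in the completion, and therefore it is zero.
Thus $f\in C_r$, and its image in $\wh C$ is $\epsilon_\phi$. Its class $\bar f$
in $C/\varpi C$ is killed by a power of $\fm$. Using \eqref{eq:eps} we obtain
\begin{equation}\label{eq:modtr}
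 \tr(\bar f,S)=\phi(S)\bmod\ell\qquad\text{for every simple module }S.
\end{equation}

\smallskip
Next we locate the support of $\bar f$. By (H2) we have $f\in C^\el$. So (H1) and
Proposition~\ref{prop:tf} show that the part of $f$ supported on non-compact
elements is zero in $C$. The compact elements are covered by compact open
subgroups. Hence $f$ is represented by a finite sum $\sum a_ig_ie_{J_i}$, with
$a_i\in\cO$ and $g_i$ a compact element normalising the open pro-$p$ subgroup
$J_i$.

On the cocentre of a ring of characteristic $\ell$, the $\ell$-th power induces
an additive map $\Psi$. We have $\Psi(z\bar f)=z^\ell\Psi(\bar f)$ for $z\in Z$,
so $\Psi(\bar f)$ is also killed by a power of $\fm$. Moreover $\Psi$ fixes
$\epsilon_\phi$ modulo $\varpi$, since this is an integral combination of
idempotents. Completion is injective on $\fm$-power torsion, so
$\Psi(\bar f)=\bar f$. Therefore
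$$\bar f=\Psi^n(\bar f)=\sum a_i^{\ell^n}g_i^{\ell^n}e_{J_i}$$
for all $n$. For large $n$ the right-hand side is supported on $\ell$-regular
elements. Thus $f\equiv f'\pmod{\varpi C}$, where $f'$ is the part of $f$
supported on the $\ell$-regular elements.

\smallskip
Finally, write $f'=\sum a_i'g_i'e_{J_i'}$ as above, with $g'_i$ now
$\ell$-regular. Then $\tr(f',\wt x)=\sum a_i'b_i$, where $b_i\in\Zl$ is the value
at $g_i'$ of the Brauer character of $x^{J'_i}$. By \eqref{eq:modtr} this sum is
congruent to $\phi(x)$, so it is non-zero. But the regular semisimple orbital
integrals of $f'$ are supported on $\ell$-regular elliptic elements, where
$\Theta_{\wt x}$ vanishes. The Weyl integration formula gives $\tr(f',\wt x)=0$,
a contradiction.
\end{proof}

\section{$\ell$-reduction of tempered representations}\label{sec:basic}

From now on we assume that $\bG$ splits over an unramified extension and that
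$\ell\nmid p|W|$. Both conditions pass to Levi subgroups.

\subsection{Basic sets for stabilisers of facets}
Let $\ff$ be a facet of the reduced building. We denote by $P_\ff$ its parahoric
subgroup, by $P_\ff^+$ the pro-unipotent radical of $P_\ff$, and by
$P_\ff^\dagger$ the stabiliser of $\ff$ in $\oG$. The finite group
$\Gamma_\ff=P_\ff^\dagger/P_\ff^+$ contains $G_\ff=P_\ff/P_\ff^+$ as a normal
subgroup. The latter is the group of rational points of a connected reductive
group over $\FF_q$, on which $\Gamma_\ff$ acts algebraically, and whose Weyl
group is a subgroup of $W$.

The index of $G_\ff$ in $\Gamma_\ff$ is prime to $\ell$. Indeed, the Kottwitz map
embeds the quotient in $\pi_1(\bG)^{\Fr}/\Lambda_G$. Since $\ell\nmid|W|$, the
group $\pi_1(\bG)$ agrees after localisation at $\ell$ with the cocharacter
lattice of the connected centre, whose Frobenius invariants are $\Lambda_G$.

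For a finite reductive group $H$, let $\cE(H,\ell')$ be the union of the Lusztig
series of $\ell$-regular semisimple elements. Let $U_\ff$ be the span of the
irreducible characters of $\Gamma_\ff$ lying over $\cE(G_\ff,\ell')$.

\begin{prop}\label{prop:fin}
 Restriction is an isomorphism from $U_\ff$ onto the space of class functions on
 the $\ell$-regular elements of $\Gamma_\ff$.
\end{prop}

\begin{proof}
Write $G_\ff=H=\bH^{\Fr}$. For the group $H$ itself the assertion is the theorem
of Geck and Hiss \cite{GH91,Ge93}, whose argument we adapt.

For $\gamma\in\Gamma_\ff$, let $U_\gamma$ be the space of functions on $H\gamma$
spanned by the extensions to $\langle H,\gamma\rangle$ of the $\gamma$-stable
members of $\cE(H,\ell')$. Let $V_\gamma$ be the space of $H$-invariant functions
on the $\ell$-regular elements of $H\gamma$. It suffices to show that
$U_\gamma\to V_\gamma$ is bijective, since we can then sum over cosets and take
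$\Gamma_\ff$-invariants. The two dimensions are the numbers of fixed points of
$\gamma$ on $\cE(H,\ell')$ and on the irreducible Brauer characters of $H$. They
are equal, because the two permutation representations are isomorphic by the
case of $H$. So we only need surjectivity.

The space $V_\gamma$ is spanned by extensions of $\gamma$-stable characters
$\chi\in\Irr H$. Let $\chi$ lie in the series of $st$, where $t$ is the
$\ell$-part. The centraliser of $t$ in the dual group is a Levi subgroup, dual to
a rational Levi subgroup $\bL$ of $\bH$. The element $t$ defines a linear
character $\hat t$ of $L=\bL^{\Fr}$ of $\ell$-power order, and
$\chi=\pm R_L^H(\hat t\psi)$ with $\psi\in\cE(L,\ell')$, see \cite{GH91}. The
triple $(\bL,\hat t,\psi)$ is determined by $\chi$ up to $H$-conjugacy. After
changing $\gamma$ within its coset, we may assume that it fixes this triple.

As $\ell\nmid|W|$, we can view $t$ as a $\gamma$-fixed $\ell$-element of
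$X(\bL)\otimes\overline{\FF}_p^\times$, where $X(\bL)$ is the character group of
$\bL$. The order of $\gamma$ on $X(\bL)$ is prime to $\ell$. Averaging shows that
$t$ lies in $X(\bL)^\gamma\otimes\overline{\FF}_p^\times$. So no coroot outside
$\bL$ vanishes on $X(\bL)^\gamma$, and a general element of this lattice defines
a $\gamma$-stable parabolic subgroup $\bP=\bL\bU$. In particular
$\langle L,\gamma\rangle\cap H=L$.

The pairs $(g,l)\in\langle H,\gamma\rangle\times\langle L,\gamma\rangle$ with
$gH=lH$ act by $x\bU\mapsto gxl^{-1}\bU$ on the Deligne--Lusztig variety
$$\{x\bU\in\bH/\bU\mid x^{-1}\Fr(x)\in\bU\cdot\Fr(\bU)\}.$$
Let $\mu(g,l)$ be the Lefschetz number, and for a function $\xi$ on $L\gamma$ put
$$R(\xi)(g)=|L|^{-1}\sum_{l\in L\gamma}\mu(g,l)\xi(l)\qquad(g\in H\gamma).$$
Extend $\psi$ to $\wt\psi$ and $\hat t$ to a linear character of $\ell$-power
order of $\langle L,\gamma\rangle$. The number $\mu(g,l)$ does not depend on the
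prime used to define cohomology, so we may take one not dividing $|H|$. By
\cite[\S11]{BR03}, the $\psi$-part of each cohomology group lies in the series of
$s$, and the $\hat t\psi$-part is concentrated in one degree. Hence
$R(\wt\psi)\in U_\gamma$, and $\pm R(\hat t\wt\psi)$ is the restriction to
$H\gamma$ of an extension of $\chi$.

If $\mu(g,l)\ne0$, the $p'$-part of $(g,l)$ has a fixed point
\cite[Thm.~3.2]{DL}, and so does its $\ell$-part. This $\ell$-part lies in
$H\times L$, and $L$ acts freely. Thus $l$ is $\ell$-regular whenever $g$ is, and
then $\hat t(l)=1$. So $R(\hat t\wt\psi)$ and $R(\wt\psi)$ agree on $\ell$-regular
elements. This proves surjectivity.
\end{proof}

\subsection{Elliptic representations}
An irreducible $K$-representation $\pi$ of depth zero is \emph{of $\ell$-regular
type} if some $\pi^{P_\ff^+}$ has a constituent in $\cE(G_\ff,\ell')$. We use the
following results of Lanard \cite{La18}. The condition then holds for all
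constituents of all $\pi^{P^+_\ff}$. These representations form a union of
Bernstein components, and $\sigma$ is of $\ell$-regular type if and only if the
constituents of $i_M^G\sigma$ are. Moreover, the unipotent $\ell$-blocks of the
groups $G_\ff$ cut out a direct factor of the category of $\Zl G$-modules.

We write $R^\el(\oG)^{\mathrm{reg}}$ for the part of $\ell$-regular type and
$R_k^\el(\oG)^0$ for the part of depth zero. By Corollary~\ref{cor:int},
reduction is defined on all of $R^\el(\oG)$.

\begin{prop}\label{prop:elliso}
 Reduction induces an isomorphism
 $R^\el(\oG)^{\mathrm{reg}}\to R_k^\el(\oG)^0$.
\end{prop}

\begin{proof}
Let $\ff$ run over representatives of the finitely many orbits of facets, and let
$\varepsilon_\ff$ be the orientation character of $P_\ff^\dagger$. To a family
$\kappa=(\kappa_\ff)$ of class functions on the groups $\Gamma_\ff$ we attach the
element $f_\kappa\in K\otimes C$ represented by
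$$g\longmapsto\sum_\ff(-1)^{\dim\ff}\vol(P_\ff^\dagger)^{-1}
  \varepsilon_\ff(g)\kappa_\ff(g^{-1}),$$
each term being extended by zero outside $P_\ff^\dagger$. If $\pi$ has depth zero
and $\kappa$ is the family of characters of the $\pi^{P_\ff^+}$, then $f_\kappa$
is the Euler--Poincar\'e function $f_\pi$ of (H4). See \cite[\S III.4]{SS}, and
\cite{MeSo} for the exactness of the resolution at this level.

Let $d^1$ multiply each $\kappa_\ff$ by the characteristic function of the
$\ell$-regular elements, and let $\pr$ project each $\kappa_\ff$ orthogonally to
$U_\ff$. On $K\otimes C$, let $u$ be multiplication by the characteristic
function of the $\ell$-regular elements, and let $e$ be the projector onto the
Bernstein components of $\ell$-regular type. Then
$$f_{d^1\kappa}=uf_\kappa,\qquad f_{\pr\kappa}=ef_\kappa.$$
The first equality is clear, and the second follows from (H1) by comparing
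traces. By the two descriptions of $C^\el$ in (H2), both $u$ and $e$ preserve
$C^\el$.

By Proposition~\ref{prop:fin}, the operator $\Delta=\pr\circ d^1$ is positive
definite on each $U_\ff$. Choose a polynomial $P$ such that $P(\Delta)\Delta$ is
the identity on all $U_\ff$. Again by Proposition~\ref{prop:fin}, for any
$\kappa$ there is a unique family $\kappa'\in\prod U_\ff$ with
$d^1\kappa'=d^1\kappa$. It is given by $\kappa'=P(\Delta)\pr d^1\kappa$, so
\begin{equation}\label{eq:poly}
 f_{\kappa'}=P(eu)\,eu\,f_\kappa,\qquad uf_{\kappa'}=uf_\kappa.
\end{equation}

Let $y$ be a combination of integral representations of $\ell$-regular type such
that $dy$ is zero in $R_k^\el(\oG)$. By Theorem~\ref{thm:ell} and (H1) we have
$uf_y=0$. For the family $\kappa$ of $y$ we have $\kappa'=\kappa$. So
\eqref{eq:poly} gives $f_y=0$, and $y$ is zero in $R^\el(\oG)$ by (H4). This
proves injectivity.

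Conversely, let $x\in R_k(\oG)$ have depth zero, and let $\kappa$ be the family of
a lift $\wt x$ of depth zero given by Theorem~\ref{thm:lift}. By \eqref{eq:poly},
$f_{\kappa'}$ lies in $eC^\el$. By (H4) it equals $f_y$ for some
$y\in R^\el(\oG)^{\mathrm{reg}}$. Then $uf_y=uf_{\wt x}$, so $x$ and $dy$ have the
same Brauer character on $\ell$-regular elliptic elements. By
Theorem~\ref{thm:ell} they are equal in $R_k^\el(\oG)$.
\end{proof}

\subsection{$\ell$-reduction}
An irreducible tempered representation of $G$ is a summand of $i_L^G\delta$,
where $\delta$ is a discrete series of a Levi subgroup $L$ and the pair
$(L,\delta)$ is unique up to conjugacy. We call it \emph{$\ell$-regular} if it is
of $\ell$-regular type and $\Lambda_L$ acts on $\delta$ by a character of finite
order prime to $\ell$. Such representations are integral by
Corollary~\ref{cor:int}. So are their Aubert duals, which have the same
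supercuspidal support.

\begin{thm}\label{thm:basic}
 Assume that $\bG$ splits over an unramified extension and that
 $\ell\nmid p|W|$. Then the reductions of the $\ell$-regular tempered irreducible
 representations of $G$ form a basis of the depth zero part of
 $\QQ\otimes R_k(G)$. The same holds for their Aubert duals. In both cases there
 is a bijection from this basis onto the simple $kG$-modules of depth zero which
 sends each element to one of its composition factors.
\end{thm}

\begin{proof}
For a Levi subgroup $M$, let $T(M)$ be the $K$-span of its $\ell$-regular
tempered irreducible representations. These spaces are compatible with induction
and conjugation. Let $T^\el(M)$ be the quotient of $T(M)$ by the sum of the
$i_L^MT(L)$ with $L\ne M$. We claim that reduction gives an isomorphism
\begin{equation}\label{eq:claim}
 T^\el(M)\xrightarrow{\ \sim\ }R_k^\el(M)^0 .
\end{equation}
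We may take $M=G$. Both sides are graded by characters of $\Lambda_G$, and the
$K$-valued characters of finite order prime to $\ell$ correspond bijectively to
the $k$-valued ones. Each of the former extends to an unramified character of $G$
of finite order prime to $\ell$. By twisting, it is enough to consider the
trivial character of $\Lambda_G$.

We use Arthur's description of tempered characters \cite{Ar93}. The span of the
summands of $i_L^G\delta$ has a basis made of two kinds of elements. Those of the
first kind are induced from a proper Levi subgroup $M'$ containing $L$, out of
the span of the summands of $i_L^{M'}\delta$. Those of the second kind are called
elliptic. They exist only if $\delta$ is fixed by some $w\in N_G(L)/L$ with
$\Lambda_L^w=\Lambda_G$. When $(L,\delta)$ runs over the conjugacy classes of
pairs with $\delta$ trivial on $\Lambda_G$, the elliptic elements form a basis of
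$R^\el(\oG)$.

Let $w$ be as above, of order $n$, and let $\omega$ be the character of
$\Lambda_L$ on $\delta$. For $\lambda\in\Lambda_L$ we have
$\omega(\lambda)^n=\omega\big(\prod_{i=1}^nw^i\lambda\big)=1$. As $n$ divides
$|W|$, the order of $\omega$ is prime to $\ell$. So every elliptic basis element
of $\ell$-regular type lies in $T(G)$. The part of $T^\el(G)$ on which $\Lambda_G$
is trivial is therefore $R^\el(\oG)^{\mathrm{reg}}$, and \eqref{eq:claim} follows
from Proposition~\ref{prop:elliso}.

Aubert duality commutes with induction and acts by a sign on $R^\el(M)$
\cite{Au}. So \eqref{eq:claim} also holds when $T(M)$ is replaced by its dual,
and the rest of the proof applies to both cases.

\smallskip
By \eqref{eq:claim} and induction on the semisimple rank, $d$ maps $T(G)$ onto the
depth zero part of $K\otimes R_k(G)$. For injectivity, let $T^j$ be the sum of
the $i_M^GT(M)$ with $\Lambda_M$ of rank at least $j$. Suppose that $x\in T^j$ and
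$dx=0$. Write
$$x\equiv\sum_Mi_M^G(x_M)\pmod{T^{j+1}},$$
where $M$ runs over representatives of the conjugacy classes of Levi subgroups
with $\Lambda_M$ of rank $j$, and $x_M\in T(M)$. The class of an induced
representation over $K$ does not depend on the parabolic subgroup. So we may
assume, by averaging, that $x_M$ is invariant under $W_M=N_G(M)/M$.

Apply $r_M^G$ to $dx$ and project to $R_k^\el(M)$. By the geometric lemma, all
terms vanish except $\sum_{w\in W_M}w\,dx_M=|W_M|\,dx_M$. By \eqref{eq:claim},
$x_M$ is then zero in $T^\el(M)$. Hence $x\in T^{j+1}$. Iterating, we get $x=0$.
Since the decomposition matrix has integer entries, we have a basis over $\QQ$.

Finally, after twisting we can split the matrix according to linkage classes.
It is then a direct sum of finite, square, non-singular matrices. A non-zero term
in the expansion of each determinant provides the bijection.
\end{proof}

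\subsection{Parameters}\label{sec:param}
Assume now that $\bG$ is split. We first describe the lift of a parameter $(s,N)$
modulo $\ell$. Since $\ell$ is very good for $G^\vee$, the cocharacters associated
with $N$ form a torsor under the unipotent radical of its centraliser, see
\cite[\S5]{Ja}. The element $s$ has finite order prime to $\ell$ and acts on this
torsor. So it fixes some $\lambda$, unique up to the centraliser of $(s,N)$. Then
$s_0=s\lambda(q^{-1/2})$ is semisimple and fixes $N$. The same argument reverses
the construction. We get a bijection between the conjugacy classes of parameters
$(s,N)$ and those of pairs $(s_0,N)$, with $s_0$ semisimple fixing $N$.

Conjugate $s_0$ into a split maximal torus and take its Teichm\"uller lift. The
centralisers of $s_0$ and of its lift have the same root system, and the two
elements have the same stabiliser in $W$. The Bala--Carter classification
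\cite[\S4]{Ja} matches their nilpotent orbits, compatibly with this stabiliser.
Thus the classes of parameters modulo $\ell$ correspond to the classes of
unramified Langlands parameters $W_F\times\SL_2(\CC)\to G^\vee(\CC)$ for which
the image $s_0$ of Frobenius has finite order prime to $\ell$. This is the lift
used in the introduction.

\begin{proof}[Proof of Theorem~1]
A representation of $\ell$-regular type belongs to the direct factor defined by
the unipotent $\ell$-blocks if and only if it is unipotent. By
Theorem~\ref{thm:basic}, it suffices to show that the $\pi(s,N,\rho)$ are exactly
the $\ell$-regular tempered unipotent irreducible representations.

By \cite[Thm.~1]{So}, the tempered unipotent irreducible representations
correspond bijectively to the enhanced bounded unramified parameters. The
correspondence is compatible with parabolic induction and central characters, and
discrete series have discrete parameters. So a summand of $i_L^G\delta$ has a
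parameter which is discrete in $L^\vee$. Its Frobenius element $s_0$ acts on the
character group $\Lambda_L$ of $L^\vee/L^\vee_{\mathrm{der}}$ by the central
character of $\delta$, up to inversion.

Discreteness forces the connected centraliser of $s_0$ in $L^\vee_{\mathrm{ad}}$
to be semisimple. The image of $s_0$ in $L^\vee_{\mathrm{ad}}$ then has finite
order, divisible only by bad primes. The kernel of
$L^\vee\to L^\vee_{\mathrm{ad}}\times L^\vee/L^\vee_{\mathrm{der}}$ is finite of
order prime to $\ell$. Hence $s_0$ has finite order prime to $\ell$ if and only
if the character of $\Lambda_L$ on $\delta$ does. This is the required statement.
\end{proof}

\begin{rem}
Let $G=\SL_2(F)$ and let $\ell$ be an odd divisor of $q+1$. The reduction of the
Steinberg representation is $1+S_0+S_1$, where $S_0$ and $S_1$ are cuspidal
modules compactly induced from the two maximal parahoric subgroups. There are
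three corresponding triples $(s,N,\rho)$. One has $N\ne0$ and gives the trivial
representation. The other two have $N=0$ and give the summands of the principal
series of the unramified quadratic character. Their reductions are $1$, $1+S_0$
and $1+S_1$, so the matrix is unitriangular. The same is true for $\GL_n(F)$
\cite{Vi98,MS14}, where the bijection of Theorem~1 is therefore unique and is
that of Vign\'eras. We expect unitriangularity for all $\bG$.
\end{rem}

Theorem~\ref{thm:basic} also shows where all simple modules of depth zero are to
be found:

\begin{cor}
 Assume that $\bG$ splits over an unramified extension and that
 $\ell\nmid p|W|$. Then every simple $kG$-module of depth zero occurs in the
 reduction of an $\ell$-regular tempered irreducible representation. If the
 module is unipotent, then so is this representation.
\end{cor}

\end{document}
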